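# Two arms, sharp noise sensitivity and the dimension of exceptional times for critical percolation on $\mathbb Z^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider critical bond percolation on $\mathbb Z^3$, and let $\alpha(n)$ be the distance-$n$ two-arms probability. We prove that two-arms probabilities are quasi-multiplicative, and that the one-arm and two-arms exponents add up to strictly less than $3$. We then show that crossing events at scale $n$ decorrelate exactly at noise level $1/(n^3\alpha(n))$, and that the exceptional times of dynamical percolation on $\mathbb Z^3$ have Hausdorff dimension $1-\beta>0$, where $\beta$ is the (upper) exponent of the percolation probability. We also obtain Kesten's scaling relation, which identifies the two-arms exponent as $3-1/\nu$. The proofs start from recent one-arm estimates of Feng and of Guo, Li and Zeng.

*Key words and phrases:* Critical percolation, two-arms exponent, noise sensitivity, dynamical percolation.

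*AMS subject classifications.* Primary 60K35; secondary 82B43.

## 1 Introduction and main results

Consider bond percolation on $\mathbb Z^3$ with parameter $p$, law $P_p$ and percolation probability $\theta(p)$. We write $\mathbb P=P_{p_c}$. Let $|x|$ be the supremum norm, $\Lambda_r(z)=\{x:|x-z|\le r\}$ and $\Lambda_r=\Lambda_r(0)$. Radii are rounded down. Let $E(U)$ be the set of edges with both endpoints in $U$. "Off $U$" means without using $E(U)$.

The *annulus* $E(r,R)$ is $E(\Lambda_R)\setminus E(\Lambda_r)$. A *crossing* is an open path in it from $\Lambda_r$ to $\partial\Lambda_R$. Let $W(r,R)$ be the probability of a crossing, and let $\pi(n)=\mathbb P(0\leftrightarrow\partial\Lambda_n)$. Let $A_2(r,R)$ be the event that two distinct clusters of $E(r,R)$ contain crossings, and let $\alpha(r,R)$ be its probability. For $r\ge R$ these annulus events are taken to be certain.

For an edge $e=\{x,y\}$, let $G(e,n)$ be the event that $x$ and $y$ are joined to $\partial\Lambda_n(x)$ by distinct clusters of $E(\Lambda_n(x))\setminus\{e\}$. Put
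$$\alpha(n)=\mathbb P(G(e,n)),\qquad N(n)=n^3\alpha(n).$$
Up to constants, $\alpha(n)$ is the probability of the event two-arms$(0,n)$ of [C15, BE20]; see Section 2.1. The symbols $c,C$ denote positive constants, and $\asymp$ means equality up to such constants.

For site percolation on $\mathbb Z^3$, Cerf [C15] showed that the two-arms exponent is at least $12/23$. Van den Berg and van Engelenburg [BE20] showed that it is at most $19$. One motivation was the conjecture $\theta(p_c)=0$, which was settled in 2026 through an inequality proposed in [KN24]. Feng [F26] then proved polynomial decay of $\pi(n)$, and Guo, Li and Zeng [GLZ26] proved quasi-multiplicativity of *one-arm* probabilities on $\mathbb Z^3$.

In the plane, two-arms events (there called four-arms events) control the near-critical regime [K87] and noise sensitivity [BKS99, GPS10]. They also control *dynamical percolation* $(\omega_t)$, in which every edge is resampled at rate one. A time $t$ is *exceptional* if $\omega_t$ has an infinite cluster. At $p_c$ there are no exceptional times in high dimensions [HPS97]. On the triangular lattice they exist [SS10] and have dimension $31/36$ [GPS10]. The planar proofs depend on duality. We prove the corresponding results on $\mathbb Z^3$.

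**Theorem 1.1.** *There are $c,\delta>0$ such that for all $1\le r\le s\le R$,*
$$c\,\alpha(r,s)\alpha(s,R)\le\alpha(r,R)\le\alpha(r,s)\alpha(s,R),\tag{1.1}$$
$$\alpha(r,R)\ge c\,(r/R)^{3-\delta}\,\pi(r)/\pi(R).\tag{1.2}$$
*Moreover $\alpha(n)\asymp\alpha(1,n)$.*

Let $f_n$ be the indicator of $\{\Lambda_n\leftrightarrow\partial\Lambda_{2n}\}$. Its mean stays away from $0$ and $1$, by Lemma 1.5 and (B) below.

**Theorem 1.2.** *Consider critical dynamical percolation on $\mathbb Z^3$.*

*(a) If $t_nN(n)\to0$, then $\mathbb P(f_n(\omega_0)\ne f_n(\omega_{t_n}))\to0$. If $t_nN(n)\to\infty$, then $\operatorname{Cov}(f_n(\omega_0),f_n(\omega_{t_n}))\to0$.*

*(b) Almost surely the set of exceptional times has Hausdorff dimension $1-\beta$, where*
$$\beta:=\limsup_{n\to\infty}\frac{\log(1/\pi(n))}{\log N(n)}\in(0,1).$$

Fix a sufficiently small $\varepsilon_0>0$. The characteristic length $L(p)$ is the least $n$ with $P_p(f_n=1)\notin[\varepsilon_0,1-\varepsilon_0]$.

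**Theorem 1.3.** *For $p\ne p_c$ close to $p_c$,*
$$|p-p_c|\,L(p)^3\alpha(L(p))\asymp1 .$$
*For $p>p_c$ also $\theta(p)\asymp\pi(L(p))$. In particular $\beta=\limsup_{p\downarrow p_c}\log\theta(p)/\log(p-p_c)$.*

Thus the two-arms exponent exists if and only if the exponent $\nu$ of $L(p)$ does, and it then equals $3-1/\nu$, as predicted by Coniglio [Co82]. We do not prove that these exponents exist. The numerical values in [W13] give a two-arms exponent of about $1.86$, and a dimension of about $0.58$.

The main step towards Theorems 1.2 and 1.3 is the following proposition. For $0<t\le1$ let $\ell(t)=\min\{n:tN(n)\ge1\}$.

**Proposition 1.4.** *For all $0<t\le1$ and $n,R\ge1$,*
$$\mathbb P(0\leftrightarrow\partial\Lambda_R\text{ in both }\omega_0\text{ and }\omega_t)\le C\,\pi(R)^2/\pi(\ell(t)),\tag{1.3}$$
$$0\le\operatorname{Cov}(f_n(\omega_0),f_n(\omega_t))\le C\,(\ell(t)/n)^c.\tag{1.4}$$

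Besides the FKG and BK inequalities, we use two recent results.

**Lemma 1.5** ([GLZ26, Theorem 1.1]). *There are $0<\kappa\le a<1$ and $K_0$ such that for $1\le r\le R$ and $n\le|x|\le2n$,*
$$c(r/R)^a\le\pi(R)/\pi(r)\asymp W(r,R)\le C(r/R)^\kappa,\qquad \mathbb P(0\leftrightarrow x\text{ in }\Lambda_{K_0n})\asymp\pi(n)^2 .$$

**Lemma 1.6** (from [F26, Theorem 2]). *Consider independent bond percolation on a finite graph, with arbitrary edge probabilities. Let $o\notin A$. If the vertex set of every fixed path from $o$ to $A$ is connected to $T$ with probability at least $q$, then $P(o\leftrightarrow T)\ge\frac q3P(o\leftrightarrow A)$.*

**Remark.** All our results depend on Lemma 1.5. Its proof in [GLZ26] uses an annulus estimate from a companion paper announced there.

Lemma 1.5 gives $\sum_{j\le n}\pi(j)\le Cn\pi(n)$. Covering by small boxes and using FKG and then BK, it also gives:

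**(B)** *For $\lambda,s\ge1$, with probability at least $c(\lambda)$ no open path of diameter at least $s$ meets $\Lambda_{\lambda s}$. The maximal number of edge-disjoint such paths has mean at most $C(\lambda)$.*

Theorem 1.1 is proved in Sections 2 and 3, and Proposition 1.4 in Section 4. We first deduce the other two theorems from them. By Theorem 1.1, for $r\le R$,
$$c\,(R/r)^\delta\,\pi(r)/\pi(R)\le N(R)/N(r)\le C(R/r)^3.\tag{1.5}$$
Hence $tN(\ell(t))\asymp1$ and $\sum_{x\in\Lambda_R}\alpha(|x|)\le CN(R)$. Since $\pi(r)/\pi(R)\le CR/r$, (1.5) also gives
$$\pi(\ell(\varepsilon))/\pi(\ell(t))\le C(\varepsilon/t)^{1/(1+\delta)}\qquad(t\le\varepsilon\le1).\tag{1.6}$$
So $\beta=\limsup_{t\to0}\log\pi(\ell(t))/\log t$ lies in $[\kappa/3,\,1/(1+\delta)]$.

**Lemma 1.7.** *For $1\le h\le n/4$ we have $W(n+h,2n-h)-W(n,2n)\le Ch/n$.*

*Proof.* Suppose that only the thinner annulus is crossed. Then some cluster $K$ of diameter at least $n/2$ meets $\Lambda_{2n}$ and has $\min_K|x|\in(n,n+h]$ or $\max_K|x|\in[2n-h,2n)$.

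For a fixed $K$, at most $Chn^2$ translates $K+v$ with $v\in\Lambda_n$ have one of these two properties. For the maximum, $v$ must lie in the boundary layer of a box. For the minimum, $-v$ must lie in $(K+\Lambda_{n+h})\setminus(K+\Lambda_n)$. To count these points, enlarge one coordinate at a time, noting that the sets involved meet axis-parallel lines in intervals of length at least $2n$. Now average over $v$, and use (B) to bound the mean number of clusters $K$. ∎

**Lemma 1.8.** *There is $c_0>0$ with the following property. Suppose that $\varepsilon N(R_0)\le c_0$ and that the edges have parameters in $[p_c-\varepsilon,p_c+\varepsilon]$. Then for $1\le r\le R\le R_0$, the probabilities of $A_2(r,R)$ and of a crossing of $E(r,R)$ are at most $C\alpha(r,R)$ and $CW(r,R)$.*

*Proof.* Choose $C_0$ such that always $\alpha(2r,R/2)\le C_0\alpha(r,R)$. We prove the first bound with constant $2C_0$, for all such parameter fields, by induction on $R$ and then downward on $r$.

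Move the parameters in $E(2r,R/2)$ linearly to $p_c$. At the end, $A_2(r,R)$ has probability at most $\alpha(2r,R/2)$. If an edge $e$ of that annulus, at distance $\rho$ from $0$, is pivotal for $A_2(r,R)$, then
$$A_2(r,\rho/2),\quad A_2(2\rho,R)\quad\text{and}\quad G(e,\rho/4)\quad\text{occur, on disjoint sets of edges.}\tag{1.7}$$
By induction and (1.1), this has probability at most $CC_0^3\alpha(r,R)\alpha(\rho)$. By Russo's formula the total change is at most $CC_0^3\varepsilon N(R_0)\alpha(r,R)$. This closes the induction if $c_0$ is small. The proof for $W$ is the same, with crossings in place of the first two events in (1.7). ∎

*Proof of Theorem 1.3.* Let $\varepsilon=|p-p_c|$. We show that $L(p)\asymp\ell(\varepsilon)$. Bounded $n$ are handled by continuity.

Suppose that $\varepsilon N(n)$ is small. Changing the parameter on $E(5n/4,7n/4)$ from $p$ to $p_c$ shows, by Lemma 1.8, that $P_p(f_n=1)\le W(5n/4,7n/4)+C\varepsilon N(n)$. Changing it on $E(n,2n)$ from $p_c$ to $p$ shows that $P_p(f_n=1)\ge W(n/2,4n)-C\varepsilon N(n)$. So $L(p)\ge c\ell(\varepsilon)$.

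Conversely, the edges that are open throughout $[0,\varepsilon]$ form a percolation with parameter at least $p_c-\varepsilon$. By the Markov property, reversibility and (1.4), the probability that $f_n=1$ at all the times $j\varepsilon/k$, $0\le j\le k$, is at most
$$(\mathbb Ef_n)^{k+1}+Ck\,(\ell(\varepsilon/k)/n)^{c}.$$
This is below $\varepsilon_0$ if $k$, and then $n/\ell(\varepsilon)$, are large constants. For $p>p_c$, argue in the same way with $1-f_n$ and the edges that are open at some time in $[0,\varepsilon]$. These have density at most $p_c+\varepsilon$. So $L(p)\le C\ell(\varepsilon)$.

Lemma 1.8 gives $\theta(p_c+\varepsilon)\le C\pi(\ell(\varepsilon))$. Finally, apply the second moment method to the time spent in $\{0\leftrightarrow\partial\Lambda_R\}$ during $[0,\varepsilon]$. By (1.3) and (1.6), for every $R$,
$$P_{p_c+\varepsilon}(0\leftrightarrow\partial\Lambda_R)\ge c\,\varepsilon\Big/\int_0^\varepsilon\frac{dt}{\pi(\ell(t))}\ \ge\ c\,\pi(\ell(\varepsilon)).\qquad∎$$

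*Proof of Theorem 1.2.* (a) The second statement follows from (1.4), (1.5) and the fact that the covariance decreases in $t$. For the first, fix a small $\eta>0$. Let $\omega'$ agree with $\omega_t$ on $E(n+\eta n,2n-\eta n)$ and with $\omega_0$ elsewhere. Summing pivotal probabilities gives $\mathbb P(f_n(\omega')\ne f_n(\omega_0))\le C(\eta)tN(n)$. Lemma 1.7 gives $\mathbb P(f_n(\omega')\ne f_n(\omega_t))\le C\eta$.

(b) We follow [HPS97, SS10]. Let $\mathcal T$ be the set of $t\in[0,1]$ at which $0\leftrightarrow\infty$. An interval of length $\varepsilon$ meets $\mathcal T$ with probability at most $\theta(p_c+\varepsilon)$, which is $\varepsilon^{\beta+o(1)}$ along a sequence. Fatou's lemma gives $\dim\mathcal T\le1-\beta$.

Let $0<\gamma<1-\beta$. Let $\mu_R$ be $1/\pi(R)$ times Lebesgue measure on the set of $t\in[0,1]$ with $0\leftrightarrow\partial\Lambda_R$. Its mean mass is $1$. By (1.3), $\mathbb E\iint|t-s|^{-\gamma}d\mu_R\,d\mu_R$ is bounded in $R$. So with positive probability some subsequence converges to a nonzero measure of finite $\gamma$-energy. Its support lies in $\mathcal T$, apart from the countably many update times. Hence $\dim\mathcal T\ge\gamma$ with positive probability. The dimension of the set of all exceptional times is almost surely constant, by ergodicity under translations of $\mathbb Z^3$. ∎

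## 2 Proof of (1.1)

An *environment* is an independent percolation on a finite subgraph of $\mathbb Z^3$ with arbitrary edge probabilities. The values $0$ and $1$ are allowed, so that we may condition on edges. A set of edges is *fresh* if they all have probability $p_c$. A *chain* is a sequence of boxes $Q_i=\Lambda_{s_i}(z_i)$, $0\le i\le m$, with $s_i\ge1$, in which consecutive boxes intersect and have radii within a factor $2$. We write $\lambda Q_i=\Lambda_{\lambda s_i}(z_i)$.

The first lemma is a form of the gluing hypothesis of [BS17]. Its derivation from Lemmas 1.5 and 1.6 is indicated in [GLZ26].

**Lemma 2.1.** *There are $M,c>0$ such that, if the boxes $MQ_i$ are fresh and $X,Y$ avoid all $2Q_i$, then*
$$P(X\leftrightarrow Q_m)\ge c^mP(X\leftrightarrow Q_0),\qquad P(X\leftrightarrow Y)\ge c^{m+1}P(X\leftrightarrow Q_0)P(Y\leftrightarrow Q_m).$$

*Proof.* We first show:

$(*)$ *Two fixed paths in $\Lambda_{5s}$ of diameter at least $s$ are connected in $\Lambda_{Ms}$ with probability at least $c$.*

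We may assume that $s$ is large. Choose vertices $x,x'$ on the two paths with $|x-x'|\ge s/2$. For $i\le s/40$, choose $x_i,x_i'$ on the paths at distance $i$ from $x,x'$. Let $S$ count the pairs $(i,j)$ with $x_i\leftrightarrow x_j'$ in $\Lambda_{Ms}$. By Lemma 1.5, $\mathbb ES\ge cs^2\pi(s)^2$.

Let $d=|x_i-x_j|\ge|i-j|$. Both $x_i$ and $x_j$ reach $\partial\Lambda_{s/5}(x)$ with probability at most $\pi(d/3)^2W(2d,s/10)\le C\pi(|i-j|)\pi(s)$. The boxes of radius $s/5$ around $x$ and $x'$ are disjoint, so $\mathbb ES^2\le Cs^4\pi(s)^4$. This proves $(*)$.

Every path from $X$ to $Q_i$ contains a path of diameter at least $s_i$ in $2Q_i$. Contract $X$ to a vertex and apply Lemma 1.6 and $(*)$ with $A=Q_i$ and $T=Q_{i+1}$. This gives the first bound. In the same way, $Y$ is connected to any path of diameter at least $s_m$ in $2Q_m$ with probability at least $cP(Y\leftrightarrow Q_m)$. One more application, with $A=Q_m$ and $T=Y$, gives the second bound. ∎

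We record two consequences, valid for $r$ larger than a constant. Suppose that $E(r,3r)$ is fresh and that $X,Y$ avoid $\{r<|x|<3r\}$. Covering $\partial\Lambda_{2r}$ by boundedly many small boxes gives
$$P(X\leftrightarrow Y)\ge c\,P(X\leftrightarrow\partial\Lambda_{2r})\,P(Y\leftrightarrow\partial\Lambda_{2r}).\tag{2.1}$$
Next, cross $E(r,8r)$ inside two thin tubes along the positive and negative first axis, and use (B) to separate the tubes. This gives
$$\alpha(r,8r)\ge c.\tag{2.2}$$

The next lemma replaces Kesten's planar separation of arms [K87]. Let $r\le r'$, let $E(r,8r')$ be fresh, and let $O\subset\Lambda_r$ and $O'\subset\{|x|\ge8r'\}$. Define three events:

- $I_\rho$: two distinct clusters of $E(\Lambda_\rho)$ each meet $O$ and $\partial\Lambda_\rho$.
- $J_\rho$: two distinct clusters off $\Lambda_\rho$ each meet $O'$ and $\Lambda_\rho$.
- $H$: two distinct clusters each meet $O$ and $O'$.

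**Lemma 2.2.** *There is an absolute constant $C_1$ such that, for every $\varepsilon>0$ and $r\ge r_0(\varepsilon)$, the conditions $P(I_{8r})\ge\varepsilon P(I_r)$ and $P(J_{r'})\ge\varepsilon P(J_{8r'})$ imply*
$$P(H)\ge c(\varepsilon)\,(r/r')^{C_1}P(I_r)P(J_{8r'}).$$

*Proof. Step 1: one isolated point on each arm.* Let $\sigma=\sigma(\varepsilon)$ be small, and put $s=\sigma r$, $s'=\sigma r'$. Condition on $E(\Lambda_r)$.

Consider a cluster $U$ of $E(\Lambda_{3r})$ that meets $O$ and $\partial\Lambda_{3r}$. Mark a vertex $z\in\partial\Lambda_{2r}$ that $U$ joins to $O$ within $\Lambda_{2r}$, by a rule depending only on the open edges of $U$. Call $U$ *bad* if another cluster crosses one of the two annuli around $z$ with radii $(4Ms,\sqrt\sigma\,r/2)$ and $(\sqrt\sigma\,r,r/2)$. Given $U$, the edges of these annuli that do not touch $U$ are fresh. So $U$ is bad with probability at most $C\sigma^{\kappa/2}$. By (B), the mean number of clusters $U$ is bounded.

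Since $I_{8r}\subset I_{3r}\subset I_r$, with probability at least $\frac\varepsilon2P(I_r)$ there are two such clusters, neither of them bad. Their marks satisfy $|z_1-z_2|>\sqrt\sigma\,r$, because of the second annulus. A cluster joining $\Lambda_{4Ms}(z_1)$ to $\Lambda_{4Ms}(z_2)$ would cross the first annulus around each mark. It would therefore equal both clusters, which is impossible.

Round the marks to a net of mesh $s$ and use the pigeonhole principle. We obtain deterministic $y_1,y_2\in\partial\Lambda_{2r}$ with $|y_1-y_2|\ge\sqrt\sigma\,r/2$ such that, for $Q_i=\Lambda_s(y_i)$ and $B_i=\Lambda_{3Ms}(y_i)$,
$$P\big(O\leftrightarrow Q_i\text{ in }\Lambda_{2r}\text{ for }i=1,2;\ B_1\not\leftrightarrow B_2\text{ in }\Lambda_{3r}\big)\ge c(\varepsilon)P(I_r).\tag{2.3}$$
The same argument from the outside gives boxes $Q_i'\subset B_i'$ of radii $s'$ and $3Ms'$, centred on $\partial\Lambda_{5r'}$, with
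$$P\big(O'\leftrightarrow Q_i'\text{ off }\Lambda_{5r'}\text{ for }i=1,2;\ B_1'\not\leftrightarrow B_2'\text{ off }\Lambda_{4r'}\big)\ge c(\varepsilon)P(J_{8r'}).\tag{2.4}$$

*Step 2: corridors.* Join $Q_i$ to $Q_i'$ by a chain, and let $T_i$ be the union of $B_i$, $B_i'$ and the $M$-fold dilated boxes of that chain. We let the chains leave $\Lambda_{2r}$ and approach $\partial\Lambda_{5r'}$ perpendicularly, with boxes of radii $s$ and $s'$. Then
$$T_i\cap\Lambda_{2r+s}\subset B_i,\qquad T_i\cap\{|x|\ge5r'-s'\}\subset B_i'.$$
Between radii $3r$ and $4r'$, the chains follow the positive and the negative first axis respectively. There their boxes have radius proportional to $|x|$, except for $C(\varepsilon)$ boxes at each end. In the two remaining shells there is room to route them at mutual distance at least $s$, respectively $s'$.

Each chain then has at most $m=C(\varepsilon)+C\log(r'/r)$ boxes. Also, $T_1$ can be covered by $m$ boxes whose doubles avoid $T_2$.

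Call an edge *exterior* if it is not in $E(T_1)\cup E(T_2)$. Let $\mathcal B$ be the event that the open exterior edges of $E(2r,5r')$ do not join $T_1$ to $T_2$, and cross neither $E(2r,2r+s)$ nor $E(5r'-s',5r')$. By (B) and FKG, $P(\mathcal B)\ge c(\varepsilon)c^m$.

Let $\mathcal D$ and $\mathcal D'$ be the non-connection events in (2.3) and (2.4), with only exterior edges allowed. On $\mathcal B\cap\mathcal D\cap\mathcal D'$ we have $T_1\not\leftrightarrow T_2$, whatever the states of the other edges. Indeed, on $\mathcal B$ an exterior path from $T_1$ to $T_2$ must visit $\Lambda_{2r}$ or $\{|x|\ge5r'\}$. In the first case it stays in $\Lambda_{2r+s}$ and so joins $B_1$ to $B_2$. In the second case it likewise joins $B_1'$ to $B_2'$.

*Step 3: gluing.* Condition on the exterior edges that are not in $E(2r,5r')$. Let $d,d'$ be the conditional probabilities of $\mathcal D,\mathcal D'$. Let $u_i,u_i'$ be those of the $i$th connection in (2.3) and (2.4), made without the edges of $T_{3-i}$. By conditional independence, the left sides of (2.3) and (2.4) are at most $\mathbb E[u_1u_2d]$ and $\mathbb E[u_1'u_2'd']$.

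By FKG, $\mathcal B\cap\mathcal D\cap\mathcal D'$ has conditional probability at least $P(\mathcal B)dd'$. By Lemma 2.1, the edges of $T_i$ together with the conditioned edges connect $O$ to $O'$ with probability at least $c^{m+1}u_iu_i'$. These three events are conditionally independent, and together they imply $H$. The products $u_1u_2d$ and $u_1'u_2'd'$ are independent, so taking expectations finishes the proof. ∎

### 2.1 Completion of the proof of (1.1)

The upper bound follows from independence. For the lower bound, fix $\varepsilon\le8^{-C_1}$ smaller than the constant in (2.2). Let $\ell\ge\ell_0$, a large constant, and put $a_k=\alpha(\ell,8^k\ell)$.

Given $k$, let $j\le k$ be maximal with $a_{j+1}\ge\varepsilon a_j$. It exists by (2.2). Apply Lemma 2.2 in the graph $E(\ell,8^{k+1}\ell)$, with $r=8^j\ell$, $r'=8^k\ell$, and $O,O'$ its two boundaries. The second condition holds by (2.2). We get
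$$a_{k+1}\ge c\,8^{-C_1(k-j)}a_j\ge c\,a_k,$$
because $a_k\le\varepsilon^{k-j-1}a_j$ when $j<k$. Exchanging the roles of inside and outside, the same argument applies to $\alpha(8^{-k}R,R)$. So changing either radius by a bounded factor changes $\alpha$ by a bounded factor, as long as the inner radius is at least $\ell_0$. Lemma 2.2 with $r=r'=s$ now gives (1.1) for these inner radii.

It remains to treat bounded inner radii. On $A_2(\ell_0,n+\ell_0)$, close all edges of $\Lambda_{\ell_0}$ and then open them one at a time. At some step an edge $e$ merges two clusters that both reach $\partial\Lambda_{n+\ell_0}$. At that moment $G(e,n)$ holds. Therefore
$$c\,\alpha(\ell_0,n+\ell_0)\le\alpha(n)\le\alpha(1,n)\le\alpha(\ell_0,n).$$
This proves (1.1) in general, and $\alpha(n)\asymp\alpha(1,n)$. The event two-arms$(0,n)$ has comparable probability, since for $e\ni0$ and $n\ge2$ it lies between $G(e,n)\cap\{e\text{ closed}\}$ and $A_2(1,n)$. ∎

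A box $B$ is *pivotal* for $\{X\leftrightarrow Y\}$ if $X\leftrightarrow B$, $Y\leftrightarrow B$ and $X\not\leftrightarrow Y$ off $B$.

**Corollary 2.3.** *Let $X,Y$ be disjoint connected sets at distance at least $8r$ from $z$, where $r\ge r_0(\varepsilon)$ and $\Lambda_{8r}(z)$ is fresh. Suppose that $\Lambda_r(z)$ is pivotal with probability at least $\varepsilon$. Then:*

*(a) each edge at $z$ is pivotal with probability at least $c(\varepsilon)\alpha(r)$;*

*(b) for $C\le h\le r$, we have $P(X\leftrightarrow Y,\text{ but not off }\Lambda_h(z))\ge c(\varepsilon)\alpha(h,r)$.*

*Proof.* Declare the edges within $X$ and within $Y$ open. Apply Lemma 2.2 around $z$, with $r'=r$ and $O'=X\cup Y$. For (a), delete the edge and let $O$ consist of its endpoints.

For (b), delete the edges of $O=\Lambda_{h/3}(z)$. We find that this box is pivotal with probability at least $c(\varepsilon)\alpha(h,r)$. Condition on the edges off $\Lambda_h(z)$, on the event that they do not connect $X$ to $Y$. By BK and (2.1), the conditional probability of $X\leftrightarrow Y$ is at least $c$ times that of $\Lambda_{h/3}(z)$ being pivotal. ∎

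## 3 Proof of (1.2)

A path *avoids* a set if none of its edges touches that set. Let $T(\ell,n)$ be the event that $E(\ell,n)$ has a crossing cluster and two edge-disjoint crossings avoiding that cluster.

We bound its probability from below by a last-pivotal-edge argument, as in [AB87]. We bound it from above by a strict improvement of the BK bound. Planar improvements of this kind, by other methods, are in [RT24].

**Lemma 3.1.** *For $m\ge2\ell\ge2$ we have $\mathbb P(T(\ell,m))\ge c(\ell/m)^3$.*

*Proof.* Let $n=4\lambda m$, with $\lambda$ a large constant. Let $u=0$, $v=(n,0,0)$ and $w=(0,n,0)$. By $(*)$ and Lemma 1.6, $w$ is connected to any fixed path from $u$ to $v$ with probability at least $c\pi(n)$. By Lemmas 1.5 and 1.6, the three points lie in one cluster with probability at least $c\pi(n)^3$.

We discard the part of this event on which the cluster leaves $\Lambda_{\lambda n}$. We also discard the part on which the annulus with radii $(n/\lambda,n/4)$ around one of the three points has two edge-disjoint crossings. By independence, BK and Lemma 1.5, these parts have probability at most $C\lambda^{-\kappa}\pi(n)^3$. So at least half of the probability remains.

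On the remaining event, Menger's theorem gives an edge of the cluster separating $u$ from $\{v,w\}$. Let $e$ be the last such edge. Its far endpoint has edge-disjoint open paths to $v$ and to $w$, and these avoid the cluster of $u$ with $e$ removed. The edge $e$ is at distance at least $n/\lambda-1$ from $u,v,w$, since otherwise one of the annuli above would be crossed twice.

Hence the translate of $T(\ell,m)$ occurs around some $z\in\ell\mathbb Z^3\cap\Lambda_{2\lambda n}$ at distance at least $3m$ from $u,v,w$. By independence,
$$c\,\pi(n)^3\le C(n/\ell)^3\,\pi(m)^3\,\mathbb P(T(\ell,m)).\qquad∎$$

**Lemma 3.2.** *For every $\eta>0$ there is $k$ such that, for all large $\ell$ and $n=2\cdot8^k\ell$,*
$$\mathbb P(T(\ell,n))\le\eta\,\alpha(\ell,n)W(\ell,n).$$

*Proof.* Put $\rho_j=2\cdot8^j\ell$ and $\Psi=\alpha(2\ell,n)W(2\ell,n)$. Condition on the configuration $\omega$ in $E(\ell,2\ell)$, and fix one of its crossing clusters $K_0$. Let $K_j$ be the cluster of $K_0$ in $E(\ell,\rho_j)$. Let $\omega'$ be an independent configuration, and define:

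- $A$: $K_k$ meets $\partial\Lambda_n$, and $\omega$ has a crossing of $E(2\ell,n)$ avoiding $K_k$.
- $A_j'$: $\omega'$ has a crossing of $E(2\ell,n)$ avoiding $K_j$.

The numbers $\Phi_j=P(A\cap A_j')$ decrease in $j$, and $\Phi_0\le\Psi$. By BK given $K_k$, the probability that $K_k$ meets $\partial\Lambda_n$ and is avoided by two edge-disjoint crossings is at most $\Phi_k$. The mean number of choices of $K_0$ is bounded. So it suffices to make $\Phi_k/\Psi$ small, uniformly in the conditioning.

Condition further on $\omega$ and $\omega'$ outside $E(\rho_j,\rho_{j+1})$. This determines $K_j$. Let $q$ and $q'$ be the conditional probabilities of $A$ and $A_j'$, so that $\Phi_j=\mathbb E[qq']$. Quasi-multiplicativity of $\alpha$ and $W$ gives $P(qq'>0)\le C\Psi$. Hence $P(q,q'\ge\varepsilon)\ge\Phi_j-C\varepsilon\Psi$.

**Claim.** *If $q,q'\ge\varepsilon$ and $\ell$ is large, then $A\cap A_j'\setminus A_{j+1}'$ has conditional probability at least $c(\varepsilon)$.*

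The claim gives $\Phi_j-\Phi_{j+1}\ge c(\varepsilon)(\Phi_k-C\varepsilon\Psi)$. Summing over $j<k$ gives $\Phi_k/\Psi\le C\varepsilon+1/(kc(\varepsilon))$, and the lemma follows. We prove the claim in three steps, writing $\rho=\rho_j$.

*Step 1: a box that the other arm does not need.* Let $s=\sigma\rho$, with $\sigma=\sigma(\varepsilon)$ small. When $K_k$ reaches $\partial\Lambda_n$, mark a vertex $z\in\partial\Lambda_{5\rho}$ joined to $K_0$ within $\Lambda_{5\rho}$, by a rule depending only on the open edges of $K_k$. Given $K_k$, another cluster joins $\Lambda_{4s}(z)$ to distance $\rho$ with probability at most $W(4s,\rho)\le\varepsilon/2$.

By the pigeonhole principle, there is a fixed $y\in\partial\Lambda_{5\rho}$ such that, with $B=\Lambda_{3s}(y)$, the following hold together with probability at least $c(\varepsilon)$:

1. $K_0\leftrightarrow\partial\Lambda_n$ in $E(\ell,n)$;
2. $K_0\leftrightarrow\Lambda_s(y)$ in $E(\ell,8\rho)$;
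3. some cluster of $E(\ell,n)$ that meets neither $K_0$ nor $B$ crosses $E(2\ell,n)$.

Event 3 is determined by $\omega$ off $B$, and events 1 and 3 imply $A$. With probability at least $c(\varepsilon)$, the configuration $\omega$ off $B$ satisfies 3 and gives each of 1 and 2 conditional probability at least $c(\varepsilon)$. Fix such a configuration.

Both event 1 and $P(A_j'\setminus A_{j+1}'\mid\omega)$ are increasing in the edges of $\omega$ in $B$. By FKG, it remains to show that
$$P(A_j')-P(A_{j+1}')\ge c(\varepsilon).\tag{3.1}$$

*Step 2: a bottleneck for $\omega'$.* Delete from $\omega'$ the edges touching $K_j$. Then $A_j'=\{X\leftrightarrow Y\}$ with $X=\Lambda_{2\ell}$ and $Y=\partial\Lambda_n$, and $E(2\rho,8\rho)$ is fresh.

By Lemma 2.1, $X$ reaches $\Lambda_{\rho/4}(y)$ within $\Lambda_{4.9\rho}$ with probability at least $c\varepsilon$. The same holds for $Y$ off $\Lambda_{5.1\rho}$. Independently, $E(4.9\rho,5.1\rho)$ is not crossed with probability at least $c$. So $\Lambda_{\rho/4}(y)$ is pivotal with probability at least $c\varepsilon^2$.

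Let $\mathcal S$ be the annulus with radii $(h,s)$ around $y$. By Corollary 2.3(b) and (1.1), with probability at least $c(\varepsilon)\alpha(h,s)$ we have $X\leftrightarrow Y$ but not off $\Lambda_h(y)$. On the other hand, $\mathcal S$ has three or more crossing clusters with probability at most $\alpha(h,s)W(h,s)$. Take $h/s$ small, depending on $\varepsilon$. Then the event
$$\mathcal C=\{X\leftrightarrow Y\text{ but not off }\Lambda_h(y),\text{ and }\mathcal S\text{ has exactly two crossing clusters}\}$$
has probability at least $c(\varepsilon)$ for $\omega'$. On $\mathcal C$, every open path from $X$ to $Y$ uses both crossing clusters of $\mathcal S$.

*Step 3: a change of coupling.* The left side of (3.1) does not change if we take $\omega$ and $\omega'$ to be *equal* on $\mathcal S$ and independent elsewhere. Indeed, the event $\{K_{j+1}=K\}$ depends only on edges touching $K$, while a path avoiding $K$ uses only other edges.

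Let $\zeta$ be the common configuration on $\mathcal S$. With probability at least $c(\varepsilon)$ we have $P(\mathcal C\mid\zeta)\ge c(\varepsilon)$. For such $\zeta$, fix one of its two crossing clusters $U$. Given $\zeta$, it reaches $\partial\Lambda_{2s}(y)$ with probability at least $c(\varepsilon)$ in $\omega'$, and hence also in $\omega$. Event 2 does not depend on $\zeta$. So (2.1), applied to $\omega$ around $y$, gives $P(U\subset K_{j+1}\mid\zeta)\ge c(\varepsilon)$.

Given $\zeta$, the events $\{U\subset K_{j+1}\}$ and $\mathcal C$ are independent. Together they imply $A_j'\setminus A_{j+1}'$. This proves (3.1). ∎

### 3.1 Completion of the proof of Theorem 1.1

Put $q(r,R)=(R/r)^3\alpha(r,R)W(r,R)$. By (1.1) and Lemma 1.5, there is $c_*>0$ with $q(r,R)\ge c_*q(r,s)q(s,R)$. By Lemmas 3.1 and 3.2, there is $K$ with $q(\ell,K\ell)\ge2/c_*$ for all large $\ell$. Iterating gives $q(r,R)\ge c(R/r)^\delta$ with $\delta=\log2/\log K$. This is (1.2). ∎

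## 4 Proof of Proposition 1.4

The revealment bound of [SS10] is not sharp when applied to single edges. We therefore first show that resampling edges at rate $1/N(\ell)$ is at least as effective as resampling boxes of size $\ell$ at a constant rate. We then apply the revealment bound to the boxes. The comparison goes through partial derivatives, as in [AG91]. A different use of differential inequalities for planar noise sensitivity is in [TV23].

Let $f$ be the indicator of $\{\Lambda_r\leftrightarrow\partial\Lambda_R\}$, with orthonormal Fourier–Walsh coefficients $\hat f(S)$. Throughout, $r$ and $\ell$ exceed a large constant, and $\|\cdot\|$ is the $L^2(\mathbb P)$ norm. Let $d(x)$ be the distance from $x$ to $\Lambda_r\cup\partial\Lambda_R$.

We write $\mathbb E^Z$ for averaging over the edges in $Z$, and we identify boxes with their edge sets. If $\omega^Z$ is $\omega$ resampled on $Z$, then
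$$\mathbb E[f(\omega)f(\omega^Z)]=\|\mathbb E^Zf\|^2=\sum_{S\cap Z=\emptyset}\hat f(S)^2 .$$
For a box or an edge $B$, put
$$D(B,Z)=\sum_{S\cap B\ne\emptyset,\ S\cap Z=\emptyset}\hat f(S)^2 .$$
This is the mean variance of $\mathbb E^Zf$ with respect to the edges of $B$. It decreases in $Z$.

**Lemma 4.1.** *For every $Z$ and $\rho\ge r$, we have $\|\mathbb E^Z1_{\{\Lambda_\rho\leftrightarrow\partial\Lambda_R\}}\|^2\le C(\rho/r)^2\|\mathbb E^Zf\|^2$.*

*Proof.* Let $g_k$ be the indicator and $H_k$ the left side for $\rho=8^kr$. If $8^{k+1}r>R$, then $H_k\le1\le C8^{2k}(\mathbb Ef)^2\le C8^{2k}H_0$.

Otherwise let $B=\Lambda_{8^{k+1}r}$. By (2.1) and Lemma 1.5, $\mathbb E^Bg_k\le C8^k\,\mathbb E^Bf$. Since $g_k\le g_{k+1}$ and $g_{k+1}$ does not depend on the edges of $B$,
$$H_k\le\mathbb E\big[\mathbb E^{Z\cup B}g_k\cdot\mathbb E^Zg_{k+1}\big]\le C8^k\sqrt{H_0H_{k+1}}.$$
Downward induction gives $H_k\le C8^{2k}H_0$. ∎

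**Lemma 4.2.** *There is $c_1\in(0,1)$ such that the following holds when $tN(\ell)\le c_1$. Let $e$ be an edge at $x$, where $r<|x|<R$ and $d(x)>2\ell$, and let $B_0=\Lambda_{2\ell}(x)$. Let $Z$ be disjoint from $B_0$. Let $Z'$ contain each edge of $B_0\setminus\{e\}$ independently with probability $1-e^{-t}$. Then*
$$D(B_0,Z)\le\frac{C}{\alpha(\ell)}\,\mathbb E\,D(e,Z\cup Z')+C\Big(\frac\ell{d(x)}\Big)^7\Big(\frac{|x|}r\Big)^2\|\mathbb E^{Z\cup B_0}f\|^2 .$$

*Proof.* Let $B_k=\Lambda_{2\cdot8^k\ell}(x)$, and let $m$ be maximal with $2\cdot8^m\ell<d(x)$. Let $P_k$ and $P_e$ be the indicators that $B_k$ and $e$ are pivotal for $f$. Then $P_e\le P_0\le\dots\le P_m$. Put
$$v_k=\mathbb E^ZP_k,\qquad u_k=\mathbb E^{Z\cup B_{k+1}}P_k,\qquad w=\mathbb E^{Z\cup B_0}P_e .$$
The oscillation of $\mathbb E^Zf$ over the edges of $B_0$ is $v_0$. Hence $D(B_0,Z)\le\|v_0\|^2$.

Take $2\varepsilon=8^{-7}$ and $k<m$. Apply Corollary 2.3(a) to each configuration off $B_{k+1}$. Together with (1.5), it gives
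$$\mathbb E^{B_{k+1}}P_e\ge c\,8^{-3k}\alpha(\ell)\,\big(\mathbb E^{B_{k+1}}P_k-\varepsilon P_{k+1}\big).$$
Average over $Z$ and use Jensen's inequality. This yields $\|(u_k-\varepsilon v_{k+1})_+\|\le C8^{3k}\|w\|/\alpha(\ell)$. Since $v_{k+1}$ does not depend on the edges of $B_{k+1}$,
$$\|v_k\|^2\le\mathbb E[u_kv_{k+1}]\le2\varepsilon\|v_{k+1}\|^2+\frac{\|(u_k-\varepsilon v_{k+1})_+\|^2}{4\varepsilon}\le8^{-7}\|v_{k+1}\|^2+C8^{6k}\frac{\|w\|^2}{\alpha(\ell)^2}.$$
Iterating,
$$\|v_0\|^2\le C\|w\|^2/\alpha(\ell)^2+8^{-7m}\|v_m\|^2 .\tag{4.1}$$
We have $v_m=\mathbb E^{Z\cup B_0}P_m$ and $B_m\subset\Lambda_{2|x|}$. So Lemma 4.1 bounds the last term of (4.1) by the last term in the statement.

To bound $w$, let $\omega'=\omega^{Z\cup Z'}$ and
$$w'=\mathbb E\big[P_e(\omega')\,1_{G(e,\ell)}(\omega)\ \big|\ \omega\text{ outside }Z\cup B_0\big].$$
First average over the resampled edges, and then apply Cauchy–Schwarz. This gives
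$$\|w'\|^2\le\alpha(\ell)\,\mathbb E\|\mathbb E^{Z\cup Z'}P_e\|^2\le C\alpha(\ell)\,\mathbb E\,D(e,Z\cup Z').$$
Also $P_e\le P_0\,1_{G(e,2\ell)}$, where the two factors depend on the edges outside and inside $B_0$ respectively. Therefore
$$0\le w-w'\le v_0\,P\big(\omega'\in G(e,2\ell),\ \omega\notin G(e,\ell)\big).$$
On the last event, $G(e,2\ell)$ is destroyed when $\omega'$ is replaced by $\omega$ on $\Lambda_\ell(x)$. As in (1.7), an edge of $\Lambda_\ell(x)$ at distance $\rho$ from $x$ is pivotal for $G(e,2\ell)$ with probability at most $C\alpha(\ell)\alpha(\rho)$. So that event has probability at most $CtN(\ell)\alpha(\ell)$. We conclude that
$$\|w\|^2/\alpha(\ell)^2\le C\,\mathbb E\,D(e,Z\cup Z')/\alpha(\ell)+Cc_1^2\|v_0\|^2 .$$
Insert this in (4.1), and take $c_1$ small enough to absorb the last term. ∎

Let $V$ be a set of points $z\in\ell\mathbb Z^3$ with $r<|z|<R$ and $d(z)\ge4\ell$. Let $b(S)$ be the number of $z\in V$ for which $S$ meets the box $\Lambda_\ell(z)$. Put
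$$F(t,s)=\sum_S\hat f(S)^2e^{-t|S|-sb(S)},\qquad \Gamma=\sum_{z\in V}\Big(\frac\ell{d(z)}\Big)^7\Big(\frac{|z|}r\Big)^2 .$$
Then $F(t,0)=\mathbb E[f(\omega_0)f(\omega_t)]$.

**Lemma 4.3.** *There is an absolute constant $s_0>0$ such that $F(t,0)\le e^{C\Gamma}F(0,s_0)$ whenever $tN(\ell)\ge1$.*

*Proof.* First let $t\le c_1/N(\ell)$ and $s\le1$. Select each edge with probability $1-e^{-t}$, and each box $\Lambda_\ell(z)$, $z\in V$, with probability $1-e^{-s}$, all independently. Let $\mathcal Z$ be the union of the selected edges and boxes. Then
$$F=\mathbb E\|\mathbb E^{\mathcal Z}f\|^2,\qquad-\partial_tF=\sum_e\mathbb ED(e,\mathcal Z),\qquad-\partial_sF=\sum_{z\in V}\mathbb ED(\Lambda_\ell(z),\mathcal Z).$$

Fix $z\in V$ and an edge $e$ of $\Lambda_\ell(z)$, and let $B_0\supset\Lambda_\ell(z)$ be as in Lemma 4.2. Let $Z$ be the union of the selected edges and boxes that have no edge in $B_0$. Let $Z'$ consist of the selected edges of $B_0\setminus\{e\}$.

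We have $D(\Lambda_\ell(z),\mathcal Z)\le D(B_0,Z)$. Moreover $\mathcal Z=Z\cup Z'$ on an event of probability at least $c$ that is independent of $(Z,Z')$. So Lemma 4.2 gives
$$\mathbb ED(\Lambda_\ell(z),\mathcal Z)\le\frac C{\alpha(\ell)}\mathbb ED(e,\mathcal Z)+C\Big(\frac\ell{d(z)}\Big)^7\Big(\frac{|z|}r\Big)^2F .$$
Averaging over $e$ and summing over $z$, we get
$$-\partial_sF\le\frac{C_2}{N(\ell)}(-\partial_tF)+C\Gamma F,$$
where we may take $C_2\ge1$. Put $s_0=c_1/C_2$, and integrate along the segment from $(c_1/N(\ell),0)$ to $(0,s_0)$. Since $F$ decreases in $t$, the lemma follows. ∎

The last lemma is the argument of [SS10, Theorem 1.8], with boxes in place of bits.

**Lemma 4.4.** *Let $r\le r_1\le\frac34R_1$, $R_1\le R$ and $\ell\le r_1$. Suppose that $V$ contains every $z\in\ell\mathbb Z^3$ whose box $\Lambda_\ell(z)$ has an edge in $E(r_1,R_1)$. Then*
$$F(0,s_0)\le W(r_1,R_1)^2+C\,W(r_1,R_1)\,\pi(R_1)/\pi(\ell).$$

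*Proof.* Let $h\ge f$ be the indicator that $E(r_1,R_1)$ is crossed. Partition that annulus into tiles, with one tile inside each box $\Lambda_\ell(z)$. Let $h_k$ be the part of the expansion of $h$ over the sets $S$ that meet exactly $k$ tiles. Since $F(0,s_0)$ is the probability that $f=1$ in two coupled configurations, we may replace $f$ by $h$. Thus
$$F(0,s_0)\le\sum_{k\ge0}e^{-s_0k}\|h_k\|^2 .$$

Choose an integer $\rho\in[r_1,R_1]$ uniformly. Explore the clusters of $\partial\Lambda_\rho$ in the annulus, revealing a whole tile whenever one of its edges is needed. This determines $h$. By Lemma 1.5, each tile is revealed with probability at most
$$\frac C{R_1}\sum_{j\le R_1}W(\ell,j)\le C\frac{\pi(R_1)}{\pi(\ell)}=:q .$$

Let $\mathcal F$ be the information revealed, and let $k\ge1$. If $S$ meets $k$ tiles and none of them is revealed, then the coefficient of $S$ in $h_k$ does not change when the revealed values are substituted. So $\mathbb E\operatorname{Var}(h_k\mid\mathcal F)\ge(1-kq)\|h_k\|^2$. It follows that
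$$\|h_k\|^2=\mathbb E\big[h\,\mathbb E(h_k\mid\mathcal F)\big]\le\|h\|\sqrt{kq}\,\|h_k\|.$$
Hence $\|h_k\|^2\le kq\,W(r_1,R_1)$. Sum over $k$. ∎

### 4.1 Completion of the proof of Proposition 1.4

Let $\ell$ be a large constant multiple of $\ell(t)$. By (1.5), $tN(\ell)\ge1$.

If $R\le100\ell$, then (1.3) follows from the trivial bound $\pi(R)$. Otherwise take
$$r=\ell,\qquad V=\{z\in\ell\mathbb Z^3:5\ell\le|z|\le R/2\},\qquad r_1=6\ell,\qquad R_1=R/4 .$$
Then $\Gamma\le C\sum_{z\in V}(\ell/|z|)^5\le C$. Lemmas 4.3 and 4.4 give $F(t,0)\le C\pi(R)^2/\pi(\ell)^2$. By independence, the left side of (1.3) is at most $\pi(\ell)F(t,0)$. This proves (1.3).

The covariance in (1.4) is nonnegative by the Fourier formula. For the upper bound we may assume $n\ge400\ell$. Put $h=\sqrt{n\ell}$ and take
$$r=n,\quad R=2n,\quad V=\{z\in\ell\mathbb Z^3:n+h\le|z|\le2n-h\},\quad r_1=n+2h,\quad R_1=2n-2h .$$
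Then $\Gamma\le C(n/\ell)^3(\ell/h)^7=C(\ell/n)^{1/2}$. By Lemmas 4.3, 4.4 and 1.7,
$$F(t,0)\le e^{C\sqrt{\ell/n}}\Big[\big(W(n,2n)+C\sqrt{\ell/n}\big)^2+C(\ell/n)^\kappa\Big].$$
Subtracting $W(n,2n)^2$ gives (1.4). ∎
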